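\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The cubic Schr\"odinger equation on compact surfaces]
{Global well-posedness in $H^{1/2}$ for the cubic Schr\"odinger equation on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation on an arbitrary compact surface without boundary is globally well-posed in $H^s$ for every $s\ge 1/2$. Previously, local well-posedness was known for $s>1/2$, by Burq, G\'erard and Tzvetkov, and global well-posedness for $s>2/3$, by Hani. We reach the endpoint through an improved bilinear estimate, obtained by adapting Huang and Sogge's use of the Keel--Tao argument on families of microlocal pieces. The solutions are continued globally by means of a modified energy built from time differences and an estimate for resonant interactions.
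\end{abstract}

\maketitle

\section{Introduction}

In this paper we close the gap between the local and the global Cauchy theory of the defocusing cubic Schr\"odinger equation on a general compact surface. We also include the endpoint, which was missing from both.

We begin with the results that hold on every surface. Let $(\Sigma,g)$ be a smooth compact Riemannian surface without boundary, and consider
\begin{equation}\label{nls}
i\partial_tu+\Delta_gu=|u|^2u,\qquad u(0)=u_0\in H^s(\Sigma).
\end{equation}
Burq, G\'erard and Tzvetkov~\cite{BGT1} showed that waves of frequency $N$ satisfy the Euclidean Strichartz estimates on time intervals of length $N^{-1}$. They deduced that \eqref{nls} is locally well-posed for $s>1/2$, and globally well-posed for $s\ge1$, where the energy is available. Zhong~\cite{Zhong} obtained global solutions below the energy space, and Hani~\cite{Hani2} extended the range to $s>2/3$. Hani's proof combines the $I$-method with his bilinear estimate \cite{Hani1},
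\begin{equation}\label{hani}
\|e^{it\Delta_g}f_1\cdot e^{it\Delta_g}f_2\|_{L^2([0,N^{-1}]\times\Sigma)}\lesssim (M/N)^{1/2}\|f_1\|_2\|f_2\|_2 ,
\end{equation}
for $f_1$ and $f_2$ spectrally localized at frequencies $N$ and $M\le N$, respectively. As far as we know, $2/3$ has remained the best exponent for general surfaces; see \cite{CSZ} for an account of the problem. This left open whether the local solutions with $1/2<s\le2/3$ are global, and whether there is a well-posedness theory at $s=1/2$. We answer both questions.

\begin{theorem}\label{main}
Let $(\Sigma,g)$ be a smooth compact surface without boundary and let $s\ge1/2$. For every $u_0\in H^s(\Sigma)$, \eqref{nls} has a solution $u\in C(\R;H^s(\Sigma))$. On any bounded interval containing $0$, it is the only solution in $L^\infty_tH^{1/2}_x$. For every $T>0$ the map $u_0\mapsto u$ is real analytic from $H^s(\Sigma)$ to $C([-T,T];H^s(\Sigma))$, and if $s>1/2$ it is Lipschitz on bounded sets.
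\end{theorem}

When $s=1/2$, our bound for $u$ on $[-T,T]$ depends on the frequency profile of $u_0$ and not only on its norm. We make no claim about $s<1/2$.

The local theory at the endpoint reduces to a dyadic estimate. If we add up \eqref{hani} over $N/M$ intervals, we get the bound $O(1)$ on $[0,M^{-1}]$, and this fails by a logarithm to control the sum over $M$ in $H^{1/2}$. We shall prove that in fact
\begin{equation}\label{gain}
\|e^{it\Delta_g}f_1\cdot e^{it\Delta_g}f_2\|_{L^2([0,M^{-1}]\times\Sigma)}\lesssim \Bigl(\frac MN+\frac1M\Bigr)^{1/4}\|f_1\|_2\|f_2\|_2 .
\end{equation}

The idea behind \eqref{gain} comes from Huang and Sogge~\cite{HS}. To extend the lossless Strichartz estimates beyond their natural time scale in nonpositive curvature, they regarded the pieces of a solution along geodesic tubes as a single element of a mixed-norm space. They proved a dispersive estimate in that space and applied the theorem of Keel and Tao~\cite{KT}. (For a nonlinear application of their estimates in three dimensions, see \cite{HQ}.) We use the same device to pass from the time scale $N^{-1}$ to the time scale $M^{-1}$. Our pieces are the restrictions of the slow wave to the tubes along which the fast wave travels, and the norm is the supremum of their $L^2$ norms. Since we never leave the semiclassical time scale of the slow wave, no curvature assumption is needed. The resulting inequality is a time-dependent relative of the geodesic restriction estimates of \cite{BGT3}.

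For the global theory we do not use the spatial multipliers of the $I$-method, whose interaction with products is delicate on a manifold. We start instead from the exact identity
\begin{multline}\label{identity}
\frac{d}{dt}\Bigl(\Im\langle u(t),u(t+h)\rangle-\frac12\int_t^{t+h}\|u(t')\|_4^4\,dt'\Bigr)\\
=-\frac12\int_\Sigma\bigl(|u(t+h)|^2-|u(t)|^2\bigr)\,|u(t+h)-u(t)|^2\,dV .
\end{multline}
After averaging in $h\le K^{-2}$, the quantity in parentheses behaves like the energy truncated at frequency $K$. The right side is quartic in $u$ and contains three time differences. Modified energies based on time derivatives were used for smooth solutions by Planchon, Tzvetkov and Visciglia~\cite{PTV}. The worst term on the right has three high frequencies and one low frequency. To treat it we carry over to surfaces the angular refinement of the bilinear estimate due to Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CKSTT}. A logarithmic loss of Brezis--Gallou\"et type \cite{BG} remains, and it is overcome by choosing the truncation frequency according to a frequency envelope \cite{Tao} of the data.

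In special geometries the threshold $1/2$ is not a barrier. Global well-posedness holds in $L^2(\R^2)$ by Dodson~\cite{Dodson}, and in $H^s(\mathbb T^2)$ for all $s>0$ by Herr and Kwak~\cite{HK}. On the round sphere the local theory extends to $s>1/4$ \cite{BGT2}. For an $I$-method on the hyperbolic plane, see Gavrus~\cite{Gavrus}. These works depend on structure which a general surface does not have.

In Section 2 we state a bilinear and a quadrilinear estimate and deduce Theorem~\ref{main} from them. Section 3 contains the proofs of these two estimates.

\section{Main arguments}

Let $H=-\Delta_g$, $P=(I+H)^{1/2}$, $\|f\|_{H^s}=\|P^sf\|_2$ and $L=i\partial_t+\Delta_g$. The letters $K,M,N,N_j$ range over $\{1,2,4,\dots\}$. Let $\Pi_N$ be the spectral projection of $P$ for $[N,2N)$, let $E_N$ be its range, and write $u_N=\Pi_Nu$. The symbols $\Pi_{\le N}$, $u_{\le N}$ and $u_{>N}$ have the obvious meaning. We shall use Bernstein's inequality
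\begin{equation}\label{bern}
\|\Pi_{\le N}\|_{L^2\to L^q}=\|\Pi_{\le N}\|_{L^{q'}\to L^2}\lesssim N^{1-2/q},\qquad 2\le q\le\infty .
\end{equation}
We also use the standard fact, which follows from \eqref{tails} below, that for $f_j\in E_{N_j}$ and every $A$,
\begin{equation}\label{product}
\Bigl|\int_\Sigma f_1f_2f_3f_4\,dV\Bigr|\lesssim_A N_1^{-A}\prod_j\|f_j\|_2\quad\text{if } N_1>2^8\max(N_2,N_3,N_4).
\end{equation}

For a Lipschitz function $u$ from a time interval to $E_N$, put
\[
\|u\|_{(\Lambda)}=\|u\|_{L^\infty_tL^2_x}+\Lambda^{-1}\|Lu\|_{L^\infty_tL^2_x}.
\]
We can continue $u$ to all of $\R$ by free solutions without changing this norm. If $u$ and $v$ take values in $E_N$ and $E_M$, then \eqref{hani} and Duhamel's formula give
\begin{equation}\label{hani2}
\|uv\|_{L^2(J\times\Sigma)}\lesssim(M/N)^{1/2}\|u\|_{(\Lambda)}\|v\|_{(\Lambda)},\qquad M\le N\le\Lambda,\quad |J|\lesssim\Lambda^{-1}.
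\end{equation}
Theorem~\ref{main} is a consequence of two improvements of \eqref{hani2}.

\begin{proposition}\label{bilprop}
Let $M\le N$ and $0<T\le1$, and let $u$ and $v$ take values in $E_N$ and $E_M$. Then
\begin{equation}\label{bil}
\|uv\|_{L^2([0,T]\times\Sigma)}\lesssim T^{1/8}M^{1/2}\Bigl(\frac MN+\frac1M\Bigr)^{1/4}\|u\|_{(N)}\|v\|_{(M)} .
\end{equation}
\end{proposition}

\begin{proposition}\label{quadprop}
Let $N_1\ge N_2\ge N_3\ge N_4$, with $N_1\le2^8N_2$. Let $N_1\le\Lambda\le N_1^{3/2}$ and set $D=N_1^{1/2}\log(2N_1)$. Suppose that $u_j$ takes values in $E_{N_j}$ and that $\|u_j\|_{(\Lambda)}\le1$, $1\le j\le4$. If $Z$ is the product of two of the $u_j$ and the complex conjugates of the other two, then for all $T>0$
\begin{equation}\label{quad}
\Bigl|\int_0^T\!\!\int_\Sigma Z\,dVdt\Bigr|\lesssim\frac{(N_3N_4)^{1/2}}{N_1}+T\Lambda\Bigl(\frac{N_4(N_4+D)}{N_1N_3}\Bigr)^{1/2}.
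\end{equation}
\end{proposition}

We postpone their proofs to Section 3. By time reversal, we only need to consider $t\ge0$.

\medskip
\noindent{\bf 2.1. The local theory.}

Fix $0<T\le1$. For functions on $[0,T]\times\Sigma$ define
\[
b_N(u)=N^{1/2}\|u_N\|_{L^\infty_tL^2_x},\qquad c_N(u)=b_N(u)+T^{1/16}N^{-1/2}\|Lu_N\|_{L^\infty_tL^2_x}.
\]
Let $X^s\subset C([0,T];H^s)$ be the Banach space with norm $\|N^{s-1/2}c_N(u)\|_{\ell^2_N}$. Set $\cD G(t)=-i\int_0^te^{i(t-t')\Delta_g}G(t')\,dt'$, so that $L\cD G=G$.

\begin{lemma}\label{trilemma}
Let $u^1,u^2,u^3\in L^\infty_tH^{1/2}_x$ and $G=u^1\overline{u^2}u^3$. Then for every $A>0$
\begin{equation}\label{tri}
c_N(\cD G)\lesssim_A T^{1/16}\sum_{j=1}^3\Bigl(\prod_{i\ne j}\|c(u^i)\|_{\ell^\infty}\Bigr)\sum_K\min\Bigl\{\Bigl(\frac NK\Bigr)^{1/6},\Bigl(\frac KN\Bigr)^{A}\Bigr\}c_K(u^j).
\end{equation}
\end{lemma}

\begin{proof}
Since $H^{1/2}\subset L^4$, we may expand each factor dyadically. Consider a term $u_1u_2u_3$ with frequencies $N_1\ge N_2\ge N_3$; conjugates play no role here. Let $b_j$ and $c_j$ be the sizes of its factors. The terms with $N>2^8N_1$ are handled by \eqref{product}, so we assume that $N\le2^8N_1$.

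By \eqref{bern},
\[
N^{-1/2}\|\Pi_N(u_1u_2u_3)\|_2\lesssim N^{1/6}\|u_1\|_2\|u_2\|_6\|u_3\|_6\lesssim N^{1/6}N_1^{-1/2}(N_2N_3)^{1/6}b_1b_2b_3 .
\]
Summing over $N_2,N_3\le N_1$ produces the factor $(N/N_1)^{1/6}$. This takes care of the second term in $c_N(\cD G)$.

To bound $b_N(\cD G)$, we test against a free solution $z$ with values in $E_N$ and $\|z\|_{(N)}=1$. Note that $N_j^{1/2}\|u_j\|_{(N_j)}\le T^{-1/16}c_j$. Two applications of \eqref{bil} give
\[
N^{1/2}\|u_1u_3\|_{L^2_{t,x}}\|u_2z\|_{L^2_{t,x}}\lesssim T^{\frac14-\frac3{16}}\Bigl(\frac N{N_1}\Bigr)^{1/2}\Bigl(\frac{N_3}{N_1}+\frac1{N_3}\Bigr)^{1/4}\gamma_{N_2}\,c_1c_2c_3 ,
\]
where $\gamma_{N_2}=(N_2/N+1/N_2)^{1/4}$ for $N_2\le N$ and $\gamma_{N_2}=(N/N_2)^{1/2}$ for $N_2>N$. The sums over $N_2$ and over $N_3\le N_1$ are uniformly bounded, and \eqref{tri} follows.
\end{proof}

By \eqref{tri} and Schur's test, for $s\ge1/2$,
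\[
\|\cD(u^1\overline{u^2}u^3)\|_{X^s}\lesssim_sT^{1/16}\sum_j\|u^j\|_{X^s}\prod_{i\ne j}\|u^i\|_{X^{1/2}} .
\]
Also $\|e^{it\Delta_g}u_0\|_{X^s}\approx\|u_0\|_{H^s}$. We apply the contraction principle to the equation $u=e^{it\Delta_g}u_0+\cD(|u|^2u)$ in the norm $\|\cdot\|_{X^{1/2}}+\kappa\|\cdot\|_{X^s}$, where $\kappa=(1+\|u_0\|_{H^s})^{-1}$. This gives a solution on an interval whose length depends only on $s$ and on a bound for $\|u_0\|_{H^{1/2}}$, and it satisfies $\|u\|_{X^s}\lesssim\|u_0\|_{H^s}$. On this interval the solution map is Lipschitz on bounded sets. It is real analytic by the implicit function theorem, since the equation is polynomial.

Next let $u\in L^\infty_tH^{1/2}_x$ be any solution. By \eqref{bern}, $\|Lu_N\|_2\lesssim N^{1/2}\|u\|_4^3$, so $\|c(u)\|_{\ell^\infty}$ is bounded uniformly in $T\le1$. If $\tilde u$ is another such solution with the same data, \eqref{tri} gives
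\[
\|c(u-\tilde u)\|_{\ell^\infty}\le CT^{1/16}\|c(u-\tilde u)\|_{\ell^\infty}.
\]
Hence $u=\tilde u$ for small $T$, and iteration proves the uniqueness assertion of Theorem~\ref{main}.

\medskip
\noindent{\bf 2.2. A modified energy.}

Fix $u_0\in H^{1/2}$ and $T>0$. For the rest of this section, implicit constants may depend on $\Sigma$ and on a bound for $\|u_0\|_{H^{1/2}}$. Define the frequency envelope
\[
e_K=K^{-1/8}+\sum_M\min(M/K,K/M)^{1/8}\,M\|\Pi_Mu_0\|_2^2 .
\]
Then $\sum_Ke_K\lesssim1$ and $e_M\le\max(M/K,K/M)^{1/8}e_K$. Moreover,
\begin{equation}\label{data}
\sum_M\min(M,K)^2\|\Pi_Mu_0\|_2^2\le Ke_K .
\end{equation}
The summability of $e_K$ implies that $\liminf_{N\to\infty} e_N\log N=0$. So we can choose $N\ge 4$ for which
\begin{equation}\label{rho}
\varrho=e_N\log N+\sup_{K\ge N}e_K
\end{equation}
is as small as we like. Note that $\varrho\ge N^{-1/8}$.

Let $u\in C(\R;H^2)$ be the global solution with the smooth data $\Pi_{\le n}u_0$, which exists by \cite{BGT1}. The following bound is uniform in $n$.

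\begin{proposition}\label{apriori}
If $\varrho$ is small enough in terms of $\Sigma$, $T$ and $\|u_0\|_{H^{1/2}}$, then
\begin{equation}\label{goal}
\|u_{\le K}(t)\|_{H^1}^2\le50\,Ke_K\qquad\text{for all } K\ge N \text{ and } 0\le t\le T .
\end{equation}
\end{proposition}

At $t=0$, \eqref{goal} holds with the constant $4$. Since $u\in C(\R;H^1)$ and $Ke_K\ge1$, it suffices by continuity to prove \eqref{goal} on an interval $[0,T']\subset[0,T]$ on which it holds with $100$ in place of $50$. We assume this from now on.

Put $\la=(Ne_N)^{1/2}$, so that $1\le\la\le N^{1/2}$, and set
\[
a_M=\min(1,\la/M)\ \ \text{ if } M<N,\qquad a_M=(e_M/M)^{1/2}\ \ \text{ if } M\ge N .
\]
By our assumption and conservation of mass, $\|u_M\|_2\lesssim a_M$. In what follows $K\ge N$. We have
\begin{equation}\label{slow}
\begin{gathered}
Ma_M\le Ka_K\quad\text{if } M\le K,\qquad Ma_M\le (M/K)^{7/16}Ka_K\quad\text{if } N\le M\le K,\\
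a_M\le(K/M)^{7/16}a_K\quad\text{if } M\ge K .
\end{gathered}
\end{equation}
We use \eqref{bern}, together with the Cauchy--Schwarz inequality for the frequencies below $N$, to get
\begin{equation}\label{ubounds}
\begin{gathered}
\|u_{\le K}\|_\infty\lesssim\la(\log N)^{1/2}+Ka_K\lesssim(\varrho K)^{1/2},\\
\|u_{>K}\|_2\lesssim a_K,\qquad\|u_{>K}\|_3\lesssim K^{1/3}a_K,\qquad \|u_{>K}\|_{H^{1/2}}\lesssim1 .
\end{gathered}
\end{equation}

Let $F(u)=|u|^2u$. Then $\|F(u_{\le K})\|_{H^1}\lesssim K^2a_K$ and $\|F(u_{\le K})\|_2\lesssim K$. The difference $F(u)-F(u_{\le K})$ is $O(|u_{\le K}|^2|u_{>K}|+|u_{>K}|^3)$. It is therefore the sum of a function of size $Ka_K$ in $L^2$ and a function of size $Ka_K^3$ in $L^1$. By \eqref{bern}, its image under $\Pi_{\le K}$ has $L^2$ norm $O(Ka_K)$. Writing $F=F(u)$, we conclude that
\[
\|\Pi_{\le K}F\|_{H^1}\lesssim K^2a_K,\qquad \|\Pi_{\le N}F\|_2\lesssim N .
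\]
Arguing as for \eqref{ubounds}, we also get
\begin{equation}\label{Fbounds}
\|\Pi_MF\|_2\lesssim\max(M,N)\,a_M,\qquad\|\Pi_{\le K}F\|_\infty\lesssim K(\varrho K)^{1/2}.
\end{equation}

Now let $0<h\le K^{-2}$ and $0\le t\le T'-K^{-2}$, and write $u^h(t)=u(t+h)$. We split
\[
u^h-u=v+r,\qquad r(t)=-i\int_0^h\Pi_{\le K}F(t+t')\,dt' .
\]
Thus $v_M=-i\int_0^hHu_M(t+t')\,dt'$ for $M\le K$, and $v_M=u_M^h-u_M$ for $M>K$. Set $\theta_M=\min(1,M/K)^2$. The preceding bounds give
\begin{equation}\label{vr}
\begin{gathered}
\|v_M\|_{(\max(M,N))}\lesssim\theta_Ma_M,\qquad\|v\|_2\lesssim a_K,\qquad\|v\|_3\lesssim K^{1/3}a_K,\\
\|r\|_{H^1}\lesssim a_K,\qquad\|r\|_\infty\lesssim(\varrho/K)^{1/2}.
\end{gathered}
\end{equation}

Define
\[
\cH_h(t)=\Im\langle u,u^h\rangle-\frac12\int_t^{t+h}\|u\|_4^4\,dt',\qquad R_h(t)=\int_\Sigma(|u^h|^2-|u|^2)\,|u^h-u|^2\,dV .
\]
The equation gives $\frac d{dt}\langle u,u^h\rangle=i\int(|u^h|^2-|u|^2)\,u\overline{u^h}\,dV$. Since $2\Re(u\overline{u^h})=|u|^2+|u^h|^2-|u^h-u|^2$, we obtain $\cH_h'=-\frac12R_h$, which is \eqref{identity}. The estimate that we need for the right side is the following.

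\begin{lemma}\label{fluxlemma}
For $K\ge N$, $0<h\le K^{-2}$ and $0\le t\le T'-K^{-2}$,
\[
\Bigl|\int_0^tR_h\,dt'\Bigr|\lesssim(1+T)\,\varrho^{1/2}a_K^2 .
\]
\end{lemma}

We prove the lemma in the next subsection, after showing how it yields the proposition.

\begin{proof}[Proof of Proposition~\ref{apriori}]
By Duhamel's formula,
\[
\Im\langle u,u^h\rangle=\langle\sin(hH)u,u\rangle+\int_0^h\Re\bigl\langle e^{i(h-t')H}u(t),F(t+t')\bigr\rangle\,dt' .
\]
By \eqref{ubounds} and \eqref{vr}, both $e^{i(h-t')H}u(t)$ and $u(t+t')$ differ from $u(t)$ by $O(1)$ in $H^{1/2}$, and hence in $L^4$. Therefore
\[
\cH_h=\langle\sin(hH)u,u\rangle+h\Bigl(\tfrac12\|u\|_4^4+O(1+\|u\|_4^3)\Bigr).
\]
It follows that $\mathbf H_K=K^4\int_0^{K^{-2}}\cH_h\,dh$ satisfies
\[
\mathbf H_K=\langle\omega_K(H)u,u\rangle+\tfrac14\|u\|_4^4+O(1+\|u\|_4^3),\qquad\omega_K(x)=K^4\,\frac{1-\cos(x/K^2)}x .
\]
We have $0\le\omega_K(x)\le\min(x,K^2)$ for $x\ge0$, and $\omega_K(x)\ge x/10$ for $0\le x\le4K^2$. Together with \eqref{data}, this gives
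\[
\mathbf H_K(0)\le4Ke_K+O(1),\qquad\|u_{\le K}(t)\|_{H^1}^2\le10\,\mathbf H_K(t)+O(1).
\]
By Lemma~\ref{fluxlemma}, $|\mathbf H_K(t)-\mathbf H_K(0)|\lesssim(1+T)\varrho^{1/2}Ke_K$. Also $Ke_K\ge N^{7/8}\ge\varrho^{-1}$. So for small $\varrho$ we obtain \eqref{goal}, with the constant $45$, on $[0,T'-K^{-2}]$.

Over a time interval of length $K^{-2}$, the norm $\|u_{\le K}\|_{H^1}$ changes by at most $K^{-2}\sup\|\Pi_{\le K}F\|_{H^1}\lesssim K^{-1}(Ke_K)^{1/2}$. This covers the remaining times, as well as the case $T'<K^{-2}$.
\end{proof}

\medskip
\noindent{\bf 2.3. The increment of the modified energy: Proof of Lemma~\ref{fluxlemma}.}

Put $z=u^h+u$. Then $R_h=\Re\int(v+r)\,|v+r|^2\,\overline z\,dV$. We split $z=z_{\le K}+z_{>K}$. By \eqref{ubounds} and \eqref{vr}, the terms that contain $r$ are bounded at each time by
\[
\|r\|_\infty\Bigl(\bigl\||v|+|r|\bigr\|_2^2\,\|z_{\le K}\|_\infty+\bigl\||v|+|r|\bigr\|_3^2\,\|z_{>K}\|_3\Bigr)\lesssim\varrho\,a_K^2 .
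\]

It remains to estimate $\iint v\,v\,\overline v\,\overline z$. We expand dyadically and label the four frequencies so that $N_1\ge N_2\ge N_3\ge N_4$. Write $a_j=a_{N_j}$ and $\theta_j=\theta_{N_j}$. By \eqref{Fbounds}, $\|z_M\|_{(\max(M,N))}\lesssim a_M$. Since $\theta_M$ is nondecreasing, the product of the sizes of the four factors is
\[
O(\theta_1^2\theta_3\,a_1a_2a_3a_4),
\]
whichever factor comes from $z$. There are three cases.

\smallskip
\emph{Case 1: $N_1>2^8N_2$.} We use \eqref{product} and $\theta_1\le N_1^2/K^2$. The total contribution is $O(TK^{-2})$. This is $O(T\varrho\, a_K^2)$, because $a_K^2\ge K^{-9/8}$.

\smallskip
\emph{Case 2: $N_1\le2^8N_2$ and $N_1\le N^{2/3}$.} We put the two lowest frequencies in $L^\infty$ and use $N_ja_j\le\la$. The total is bounded by
\[
T\sum K^{-6}N_1^2N_3^2\,\la^4\lesssim TK^{-6}N^{8/3}\la^4\log N\lesssim TN^{-1/4}a_K^2 ,
\]
since $\la^2\le N$ and $\la\le Ka_K$.

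\smallskip
\emph{Case 3: $N_1\le2^8N_2$ and $N_1>N^{2/3}$.} Here Proposition~\ref{quadprop} applies with $\Lambda=\max(N,N_1)$. Let $\nu=N_1/K$. By \eqref{slow},
\begin{equation}\label{top}
\theta_1^2a_1a_2\lesssim\min(\nu^2,\nu^{-7/8})\,a_K^2 .
\end{equation}
We also have $\sum_{M\le M'}M^{1/2}a_M\lesssim\la^{1/2}+\log(2M')$ for every $M'$. So the first term in \eqref{quad}, multiplied by $a_3a_4$ and summed over $N_3$ and $N_4$, is
\[
O\bigl((\la+\log^2N_1)/N_1\bigr)=O(N^{-1/6}).
\]
By \eqref{top}, its total contribution is $O(N^{-1/6}a_K^2)$.

For the second term in \eqref{quad} we note that
\[
\Lambda N_1^{-1/2}\le K^{1/2}\max(\nu^{-1/2},\nu^{1/2}),\qquad D^{1/2}\lesssim K^{1/4}(\log K)^{1/2}\max(1,\nu)^{5/16}.
\]
In view of \eqref{top}, the sum over $N_1$ converges geometrically. We are left with $O(Ta_K^2S)$, where
\[
S=\sum_{N_4\le N_3}\theta_3a_3\Bigl(\frac K{N_3}\Bigr)^{1/2}\Bigl(N_4a_4+K^{1/4}(\log K)^{1/2}N_4^{1/2}a_4\Bigr).
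\]
With $\mu=N_3/K$, we have
\[
\theta_3a_3\mu^{-1/2}\le\min(\mu^{1/2},\mu^{-15/16})\,a_K,\qquad\sum_{N_4\le N_3}N_4a_4\lesssim\la\log N+Ka_K\max(1,\mu)^{9/16}.
\]
Consequently
\[
S\lesssim a_K\la\log N+Ka_K^2+a_KK^{1/4}(\log K)^{1/2}\bigl(\la^{1/2}+\log K\bigr).
\]
The first two terms are at most $e_N\log N$ and $e_K$, so they are bounded by $\varrho$. By \eqref{slow},
\[
a_KK^{1/4}(\log K)^{1/2}\la^{1/2}\lesssim a_NN^{1/4}(\log N)^{1/2}\la^{1/2}=e_N^{3/4}(\log N)^{1/2}\le\varrho^{1/2}.
\]
Finally, $a_KK^{1/4}(\log K)^{3/2}\lesssim N^{-1/8}\le\varrho$. Hence $S\lesssim\varrho^{1/2}$, and the lemma is proved. \qed

\medskip
\noindent{\bf 2.4. End of the proof of Theorem~\ref{main}.}

Let $u^{(n)}$ be the solution with data $\Pi_{\le n}u_0$. By \eqref{goal},
\[
\sup_{0\le t\le T}\|u^{(n)}(t)\|_{H^{1/2}}^2\lesssim Ne_N+\sum_Ke_K ,
\]
uniformly in $n$. So we can divide $[0,T]$ into finitely many intervals, independent of $n$, on each of which the results of Subsection 2.1 apply. They show that $u^{(n)}$ converges in $C([0,T];H^{1/2})$ to a solution with data $u_0$. If $u_0\in H^s$, the same subdivision (refined according to $s$) gives persistence of regularity and analytic dependence near $u_0$.

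If $u_0$ ranges over a bounded subset of $H^s$ with $s>1/2$, then $e_K\lesssim K^{-\kappa}$ uniformly, for some $\kappa>0$. One choice of $N$ then works for the whole set, and this gives the Lipschitz bound. \qed

\section{Proof of Propositions~\ref{bilprop} and~\ref{quadprop}}

Let $c_0=2^{-12}$, and let $\e>0$ be a sufficiently small absolute constant. Constants may depend on $\e$, except in terms written as $O(\e)$ or $O(\e N)$.

We cover $\Sigma$ by finitely many charts in which $|g^{jk}-\delta^{jk}|\le\e$, and we choose real cutoffs $\chi_i$ in these charts so that $\int_\Sigma f\,dV=\sum_i\int\chi_i^4f\,dx$. It is enough to work with one of them, say $\chi$. Extend $g^{jk}$ smoothly to $\R^2$, keeping the bound above and making it constant outside a compact set. Put
\[
\cL=i\partial_t+\partial_jg^{jk}\partial_k .
\]
The semiclassical functional calculus \cite[\S2]{BGT1} shows that, for $f\in E_M$ and all $A$ and $k$,
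\begin{equation}\label{tails}
\begin{aligned}
\|\mathbf 1_{|D|\ge K}\,\chi f\|_{H^k}&\lesssim K^{-A}\|f\|_2\qquad\text{for real } K\ge3M,\\
\|\mathbf 1_{|D|\le M/2}\,\chi f\|_{H^k}&\lesssim M^{-A}\|f\|_2 .
\end{aligned}
\end{equation}
(When it is not the number in Proposition~\ref{quadprop}, $D$ stands for $-i\nabla_x$.) If $u$ takes values in $E_M$ and $m$ is a smooth cutoff at a scale $\gtrsim M$, a commutator estimate gives
\begin{equation}\label{comm}
\|\cL\, m(D)\chi u\|_2\lesssim\|Lu\|_2+M\|u\|_2 .
\end{equation}
We shall also use a weighted Bernstein inequality, which follows by writing $f$ as a convolution. If $\hat f$ is supported in $B(\xi_0,R)$ and $0<\rho(x)\lesssim\langle R(x-y)\rangle^{10}\rho(y)$, then
\begin{equation}\label{wbern}
\|\rho\,(D-\xi_0)^\alpha f\|_2\lesssim R^{|\alpha|}\|\rho f\|_2 .
\end{equation}

\medskip
\noindent{\bf 3.1. Cells and tubes.}

Fix a large $N$ and a number $\Lambda$ with $N\le\Lambda\le N^{3/2}$, and let
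\[
\ell=N^{-1/2},\qquad\tau=N^{-3/2},\qquad w(x)=\langle x\rangle^{-10}.
\]
By a \emph{wave} we mean a function $u$ on $\R\times\R^2$ whose spatial Fourier transform is supported in $|\xi|\le5N$ and which satisfies
\[
\|u\|_{L^\infty_tL^2_x}+\Lambda^{-1}\|\cL u\|_{L^\infty_tL^2_x}\lesssim1 .
\]
We say that it has \emph{momentum} $\xi_0$ if this support lies in $B(\xi_0,\e N)$.

Choose $\eta\in C_0^\infty((-1,1))$ with $\sum_n\eta(t-n)^4=1$. Choose also a real Schwartz function $\psi$ on $\R^2$, with $\hat\psi$ supported in the unit ball, such that $\sum_n\psi(x-n)^4=1$. By Poisson summation, the latter is only a normalization. For each cell $Q=(t_Q,x_Q)\in\tau\Z\times\ell\Z^2$ let
\[
\psi_Q=\eta\Bigl(\frac{t-t_Q}\tau\Bigr)\psi\Bigl(\frac{x-x_Q}\ell\Bigr),
\]
so that $\sum_Q\psi_Q^4=1$. Define
\[
\cE_Q(u)=\int_{|t-t_Q|\le\tau}\int w\Bigl(\frac{x-x_Q}\ell\Bigr)\bigl(\tau^{-1}|u|^2+\tau|\cL u|^2\bigr)\,dxdt=\cE_Q^0(u)+\cE_Q^1(u).
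\]
In each cell we freeze the coefficients. Put $\Delta_Q=g^{jk}(x_Q)\partial_j\partial_k$ and
\[
\|f\|_{Y_Q}^2=\tau^{-1}\|f\|_{L^2_{t,x}}^2+\tau\|(i\partial_t+\Delta_Q)f\|_{L^2_{t,x}}^2 .
\]
Since $\ell N^2=N/\ell=\tau^{-1}$ and $|g(x)-g(x_Q)|\lesssim|x-x_Q|$, \eqref{wbern} shows that every wave satisfies
\begin{equation}\label{cell}
\|\psi_Qu\|_{Y_Q}^2\lesssim\cE_Q(u).
\end{equation}

Let $J$ be an interval of length $c_1/\Lambda$, and let $J^*$ be its $\tau$-neighborhood. Consider the Hamilton flow of $p(y,\zeta)=g^{jk}(y)\zeta_j\zeta_k$. We take $c_1$ so small that, for $|\zeta|\le7N$, $\zeta$ changes by at most $\e N$ during $J^*$. A \emph{$\xi_0$-ray} is the spatial projection $\gamma$ of a trajectory along which $\zeta\in B(\xi_0,3\e N)$ on $J^*$. It satisfies
\begin{equation}\label{ray}
\dot\gamma=2\xi_0+O(\e N),\qquad |\gamma^{(k)}|\lesssim_kN^k\quad (k\ge1).
\end{equation}
The piece of a wave $v$ along $\gamma$ is measured by
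\[
W_\gamma(v)=\int_{J^*}\int w\Bigl(\frac{x-\gamma(t)}\ell\Bigr)|v|^2\,dxdt .
\]

The next lemma rests on the usual transport of wave packets; compare \cite{KoTa}.

\begin{lemma}\label{tubelemma}
Let $u$ be a wave with momentum $\xi_0$. Let $v$ be a wave with frequencies $|\xi|\le M$, where $1\le M\le5N$, and set $\kappa=\min(1,\ell M)$. Then
\begin{equation}\label{tube}
\sum_{t_Q\in J}\cE_Q(u)\cE_Q(v)\lesssim\tau^{-1}\sup_\gamma W_\gamma(v)+\tau\Lambda\kappa^2 ,
\end{equation}
where the supremum is over $\xi_0$-rays.
\end{lemma}

\begin{proof}
We have
\[
\sum_{t_Q\in J}\cE_Q^0(u)\lesssim(\tau\Lambda)^{-1},\qquad\sum_{t_Q\in J}\cE_Q^1(u)\lesssim\tau\Lambda\le1 .
\]
Also $\cE_Q^0(v)\lesssim\kappa^2$ and $\cE_Q^1(v)\lesssim(\tau\Lambda)^2\kappa^2$. For $M\ge\ell^{-1}$ these last bounds are trivial. For $M\le\ell^{-1}$ they follow from Bernstein's inequality, applied to $v$, $\partial_tv$ and the spatial derivatives of $v$, since then $M^2\le\Lambda$. So all the terms in \eqref{tube} that involve $\cE^1_Q$ are $O(\tau\Lambda\kappa^2)$.

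Let $\phi$ be a Schwartz function with $\hat\phi$ supported in the unit ball and $\|\phi\|_2=(2\pi)^{-1}$. For $z=(y,\zeta)$ put
\[
\phi_z(x)=\ell^{-1}e^{i\zeta\cdot(x-y)}\phi\bigl((x-y)/\ell\bigr).
\]
Then $\int|\langle f,\phi_z\rangle|^2dz=\|f\|_2^2$. Plancherel's theorem in $\zeta$ also gives
\begin{equation}\label{husimi}
\int w\Bigl(\frac{x-x_Q}\ell\Bigr)|f|^2\,dx\approx\int w\Bigl(\frac{y-x_Q}\ell\Bigr)|\langle f,\phi_z\rangle|^2\,dz .
\end{equation}

Let $z(t)=(y(t),\zeta(t))$ be the trajectory through $z$ at the initial time of $J^*$, and let $\dot S=p(z(t))$. A direct computation gives
\[
\cL\bigl(e^{iS}\phi_{z(t)}\bigr)=Ne^{iS}\tilde\phi_{z(t)} .
\]
Here $\tilde\phi_z$ is defined like $\phi_z$, but with a profile that depends on $z$ and stays in a bounded subset of the Schwartz class for $|\zeta|\le7N$. Indeed, the main terms combine into the multipliers
\[
p(y,\zeta)+\partial_yp(y,\zeta)\cdot(x-y)-p(x,\zeta)\quad\text{and}\quad2i\ell^{-1}\bigl(g(x)-g(y)\bigr)\zeta ,
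\]
acting on $\phi$ and on $\nabla\phi$, and both have size $N$ when $|x-y|\approx\ell$. The kernel $\langle\tilde\phi_z,\tilde\phi_{z'}\rangle$ decays rapidly in $|y-y'|/\ell+\ell|\zeta-\zeta'|$. By Schur's test,
\[
\int_{|\zeta|\le7N}|\langle f,\tilde\phi_z\rangle|^2dz\lesssim\|f\|_2^2 .
\]

Now set $a(z)=\sup_{t\in J^*}|\langle u(t),\phi_{z(t)}\rangle|$. This vanishes unless $y(t)$ is a $\xi_0$-ray. Moreover,
\[
\Bigl|\frac d{dt}\langle u,e^{iS}\phi_{z(t)}\rangle\Bigr|\le|\langle\cL u,\phi_{z(t)}\rangle|+N|\langle u,\tilde\phi_{z(t)}\rangle| .
\]
Since the flow preserves $dz$, we obtain $\|a\|_{L^2}\lesssim1+|J^*|(\Lambda+N)\lesssim1$. A ray moves by $O(\ell)$ in time $\tau$, so \eqref{husimi} yields
\[
\cE_Q^0(u)\lesssim\int a(z)^2\,w\Bigl(\frac{y(t_Q)-x_Q}\ell\Bigr)dz .
\]
Multiply by $\cE^0_Q(v)$ and sum over $Q$, using that the discrete convolution of $w$ with itself is $O(w)$. This gives \eqref{tube}.
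\end{proof}

\begin{lemma}\label{crosslemma}
Let $\gamma$ be a $\xi_0$-ray, where $|\xi_0|\le6N$. Let $v$ be a wave with frequencies $|\xi|\le M$ and with momentum $\xi_0'$, where $|\xi_0-\xi_0'|\ge c_0N$. Then
\begin{equation}\label{cross}
W_\gamma(v)\lesssim\tau\min(1,\ell M).
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega$ be the unit vector in the direction of $\xi_0'-\xi_0$. For $\sigma\ge\ell$, put
\[
\Phi=\arctan\frac{\omega\cdot(x-\gamma(t))}\sigma,\qquad\rho^2=\sigma^{-1}\Bigl\langle\frac{\omega\cdot(x-\gamma(t))}\sigma\Bigr\rangle^{-2}.
\]
Then
\[
\frac d{dt}\int\Phi|v|^2=\int\rho^2\bigl(2\omega_jg^{jk}\Re(\overline vD_kv)-\omega\cdot\dot\gamma\,|v|^2\bigr)+2\int\Phi\Im(\overline v\cL v).
\]
By \eqref{wbern} and \eqref{ray}, the first integral on the right equals
\[
\bigl(2|\xi_0'-\xi_0|+O(\e N)\bigr)\int\rho^2|v|^2\ge c_0N\int\rho^2|v|^2 .
\]
Since $|J^*|\Lambda\lesssim1$, integration in time gives $\int_{J^*}\int\rho^2|v|^2\lesssim N^{-1}$.

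The choice $\sigma=\ell$ shows that $W_\gamma(v)\lesssim\ell/N=\tau$. If $M\le\ell^{-1}$, we take $\sigma=M^{-1}$. The inequality $|v(x)|^2\lesssim M^2\int w(M(x-y))|v(y)|^2dy$ shows that
\[
\int w\Bigl(\frac{x-\gamma(t)}\ell\Bigr)|v|^2\,dx\lesssim\ell^2M\int\rho^2|v|^2\,dx .
\]
Hence $W_\gamma(v)\lesssim\ell^2M/N=\tau\ell M$.
\end{proof}

\medskip
\noindent{\bf 3.2. Estimates in one cell.}

The second inequality below is a form of the angular refinement in \cite{CKSTT}.

\begin{lemma}\label{flatlemma}
Let $f_a,f_b,f_c,f_d$ have $Y_Q$-norm at most $1$ and frequencies $|\xi|\le6N$. Suppose that $|\xi|\ge c_0N$ for $f_a$ and that $|\xi|\le M\le c_0N/10$ for $f_d$. Then
\begin{equation}\label{flatbil}
\|f_af_d\|_{L^2_{t,x}}\lesssim(M/N)^{1/2}.
\end{equation}
If in addition $|\xi|\ge N_3/10$ for $f_c$, where $N_3\le N$, then
\begin{equation}\label{flatquad}
\Bigl|\iint f_af_c\overline{f_bf_d}\,dxdt\Bigr|\lesssim\Bigl(\frac MN\Bigr)^{1/2}\Bigl(\frac{M+N^{1/2}\log N}{N_3}\Bigr)^{1/2}.
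\end{equation}
\end{lemma}

\begin{proof}
After a linear change of variables close to the identity, $\Delta_Q$ is the Euclidean Laplacian $\Delta$. Each of the four functions can be written as $f=\int e^{it\sigma}e^{it\Delta}\phi_\sigma\,d\sigma$, with
\[
\int(\tau^{-1}+\tau\sigma^2)\|\phi_\sigma\|_2^2\,d\sigma\lesssim1 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{modul}
\int\|\phi_\sigma\|_2\,d\sigma\lesssim1,\qquad\int\min(|\sigma|,N^2)^{1/2}\|\phi_\sigma\|_2\,d\sigma\lesssim(N^{3/2}\log N)^{1/2}.
\end{equation}
So \eqref{flatbil} follows from Bourgain's bilinear estimate \cite{Bourgain} for free solutions. Likewise, \eqref{flatquad} follows from \eqref{modul} once we show that, for $L^2$-normalized free solutions $U_j$ with the stated frequencies,
\begin{equation}\label{free}
\Bigl|\iint e^{it\sigma}U_aU_c\overline{U_bU_d}\,dxdt\Bigr|\lesssim\Bigl(\frac MN\Bigr)^{1/2}\min(1,\alpha)^{1/2},\qquad\alpha=\frac{NM+|\sigma|}{NN_3}.
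\end{equation}

The left side is at most $\|U_aU_d\|_2\|U_b\|_4\|U_c\|_4\lesssim(M/N)^{1/2}$, so we may assume that $\alpha$ is small. The frequencies that contribute satisfy
\[
\xi_a+\xi_c=\xi_b+\xi_d,\qquad|\xi_a|^2+|\xi_c|^2-|\xi_b|^2-|\xi_d|^2=\sigma .
\]
Hence $2\xi_a\cdot\xi_c=2\xi_b\cdot\xi_d-\sigma$, and the angle between $\xi_a$ and $\xi_c$ is $\pi/2+O(\alpha)$. In particular $|\xi_b|\ge c_0N/2$. We may restrict $U_b$ to these frequencies, and then $\|U_bU_d\|_2\lesssim(M/N)^{1/2}$.

Decompose $U_a$ and $U_c$ into angular sectors of aperture $\alpha$. Each sector of one interacts with $O(1)$ sectors of the other. Consider such a pair, and suppose that the sector of $U_a$ is centered on the first axis. For fixed $\xi=\xi_a+\xi_c$, the derivative of $|\xi_a|^2+|\xi-\xi_a|^2$ with respect to the first component of $\xi_a$ has size $\gtrsim N$. The second component of $\xi_a$ ranges over an interval of length $O(\alpha N)$. So, uniformly in $E$ and $\xi$,
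\[
\int\delta\bigl(E-|\xi_a|^2-|\xi-\xi_a|^2\bigr)\,d\xi_a\lesssim\alpha ,
\]
the integral being taken over the two sectors. By Plancherel's theorem and the Cauchy--Schwarz inequality, the product of the two pieces has $L^2_{t,x}$ norm at most $C\alpha^{1/2}$ times the product of the norms of their data. Summing over the sectors by Cauchy--Schwarz gives \eqref{free}.
\end{proof}

\medskip
\noindent{\bf 3.3. The dispersive estimate for the pieces: Proof of Proposition~\ref{bilprop}.}

Let $\delta>0$ be small, and normalize $\|u\|_{(N)}=\|v\|_{(M)}=1$. It suffices to prove that
\begin{equation}\label{bilshort}
\|uv\|^2_{L^2(I\times\Sigma)}\lesssim(M/N)^{1/2}+M^{-1/2},\qquad I=[0,\delta/M].
\end{equation}
Indeed, for $T\ge1/M$ we add up $O(TM)$ translates of \eqref{bilshort}. For $T\le1/M$, \eqref{bilshort} and \eqref{bern} give $\|uv\|_{L^2}\lesssim\min(1,T^{1/2}M)\le T^{1/8}M^{1/4}$.

By \eqref{hani2}, the left side of \eqref{bilshort} is always $O(1)$. So we may assume that $M$ is large and that $M\le\delta N$. By Duhamel's formula we may also assume that $v=e^{it\Delta_g}f$ with $f\in E_M$ and $\|f\|_2=1$.

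Take $\Lambda=N$. By \eqref{tails} and \eqref{comm}, up to a negligible error, $\chi u$ is a sum of $O(1)$ waves, each with a momentum $\xi_0$ such that $N/5\le|\xi_0|\le5N$. We fix one of them and call it $u$ again. Similarly, up to an error $O(M^{-1})$ in $L^\infty$, we may replace $\chi v$ by
\[
Vf=m(D/M)\,\chi\, e^{it\Delta_g}\beta(H/M^2)f .
\]
Here $m\in C_0^\infty(|\xi|<4)$ equals $1$ for $|\xi|\le3$, and $\beta\in C_0^\infty((-5,5))$ is real and equals $1$ on $[0,4]$. For every $f\in L^2(\Sigma)$ of norm one, $Vf$ is a wave with momentum $0$.

Cover the $\tau$-neighborhood of $I$ by $O(N/M)$ consecutive intervals $J_k=[t_k,t_{k+1}]$ of length $c_1/N$. Let $\gamma_k$ be any $\xi_0$-ray on $J_k^*$, and define $T_k:L^2(\Sigma)\to L^2(J_k^*\times\R^2)$ by
\[
T_kf(t,y)=w(y)^{1/2}\,(Vf)\bigl(t,\gamma_k(t)+\ell y\bigr).
\]
Then $W_{\gamma_k}(Vf)=\ell^2\|T_kf\|^2$. Choosing the rays $\gamma_k$ linearizes the supremum in \eqref{tube}, so the following is the dispersive estimate in the $\ell^\infty L^2$ space of pieces.

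\begin{lemma}\label{displemma}
Uniformly in the choice of the rays,
\begin{equation}\label{disp}
\|T_kT_l^*\|\lesssim N^{-1/2}\langle k-l\rangle^{-1/2}.
\end{equation}
\end{lemma}

Let us assume this for the moment. We apply the $TT^*$ argument of \cite{KT} in its non-endpoint form. By the Hardy--Littlewood--Sobolev inequality,
\[
\Bigl\|\sum_kT_k^*G_k\Bigr\|_2^2\lesssim N^{-1/2}\sum_{k,l}\langle k-l\rangle^{-1/2}\|G_k\|\,\|G_l\|\lesssim N^{-1/2}\Bigl(\sum_k\|G_k\|^{4/3}\Bigr)^{3/2}.
\]
By duality, $(\sum_k\|T_kf\|^4)^{1/2}\lesssim N^{-1/2}$. Since there are $O(N/M)$ intervals, H\"older's inequality gives
\begin{equation}\label{KN}
\sum_k\|T_kf\|^2\lesssim M^{-1/2}.
\end{equation}

Multiplication by $\psi_Q$ enlarges frequency supports by at most $N^{1/2}$. We now use \eqref{flatbil}, \eqref{cell}, \eqref{tube} and \eqref{KN}, with each $\gamma_k$ nearly attaining the supremum in \eqref{tube}. This gives
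\begin{align*}
\|u\,Vf\|^2_{L^2(I\times\R^2)}&\lesssim\frac{M+N^{1/2}}N\sum_k\sum_{t_Q\in J_k}\cE_Q(u)\cE_Q(Vf)\\
&\lesssim\frac{M+N^{1/2}}N\Bigl(N^{1/2}M^{-1/2}+\frac NM\,\ell\min(1,\ell M)^2\Bigr)\\
&\lesssim(M/N)^{1/2}+M^{-1/2}.
\end{align*}
This is \eqref{bilshort}. It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{displemma}]
Let $\vartheta=|t_k-t_l|$. By \eqref{cross}, $\|T_k\|^2\lesssim\min(N^{-1/2},M/N)$. This gives \eqref{disp} if $|k-l|\le10$ or if $\vartheta\le M^{-2}$, so we exclude these cases.

The operator $m(D/M)$ is convolution with a kernel of bounded $L^1$ norm, and $w$ is integrable. Hence we may replace $T_k$ and $T_l$ by evaluation of $\chi e^{it\Delta_g}\beta(H/M^2)f$ along fixed translates of $\gamma_k$ and $\gamma_l$. Parametrize the two time intervals by $t=t_k+X/N$ and $t'=t_l+Y/N$, and call the translated rays $\Gamma(X)$ and $\tilde\Gamma(Y)$. By \eqref{ray}, their derivatives are bounded and $\Gamma'(X)\cdot\tilde\Gamma'(Y)\ge1/10$.

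Let $\mathcal K(t,x,y)$ be the kernel of $\chi e^{it\Delta_g}\beta^2(H/M^2)\chi$. The changes of variables contribute a factor $N^{-1}$. So it suffices to show that the operator with kernel
\begin{equation}\label{kern}
\mathcal K\bigl(t-t',\Gamma(X),\tilde\Gamma(Y)\bigr)
\end{equation}
has norm $O(\vartheta^{-1/2})$ from $L^2(dY)$ to $L^2(dX)$.

We use the semiclassical parametrix of \cite[\S2]{BGT1}. For $|t|\le 4\delta/M$,
\[
\mathcal K(t,x,y)=M^2\int e^{iM(x-y)\cdot\zeta-iM^2t\,q(Mt,x,\zeta)}\,a(Mt,x,y,\zeta;M)\,d\zeta+O(1).
\]
Here $q$ is smooth, $q(0,x,\zeta)=p(x,\zeta)$, and $a$ is bounded in $C_0^\infty$ and supported in $|\zeta|\le3$. The term $O(1)$ is harmless. If $\delta$ is small, then after modifying $q$ outside the support of $a$ we may assume that $q-|\zeta|^2=O(\e)$ in $C^3_\zeta(\R^2)$.

Put
\[
\sigma=M\vartheta\lesssim\delta,\qquad\mu=M^2\vartheta\ge1,\qquad\varsigma=\frac{t-t'}\vartheta,\qquad Z=\frac{\Gamma(X)-\tilde\Gamma(Y)}\sigma .
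\]
Then $1/2\le|\varsigma|\le2$, and the phase in \eqref{kern} is
\[
\mu\bigl(Z\cdot\zeta-\varsigma\,q(\sigma\varsigma,\Gamma(X),\zeta)\bigr).
\]
If $|Z|\ge20$, integration by parts bounds the integral term by $M^2(\mu|Z|)^{-10}$. By Schur's test, this part has norm $O(M^2\sigma\mu^{-10})=O(M\mu^{-1/2})=O(\vartheta^{-1/2})$.

For the rest, divide the $X$ and $Y$ axes into intervals of length $\sigma$. Each interval interacts with $O(1)$ others in the region $|Z|\le20$. On such a pair of intervals, translate and rescale by writing $X=X_0+\sigma X'$ and $Y=Y_0+\sigma Y'$. Then $Z$ is bounded, and
\[
\partial_{X'}Z=\Gamma'(X),\qquad\partial_{Y'}Z=-\tilde\Gamma'(Y),\qquad\partial_{X'}\partial_{Y'}Z=0 .
\]
All derivatives of $\varsigma$ and $\Gamma(X)$ in the new variables are $O(M/N+\sigma)=O(\delta)$.

Stationary phase in $\zeta$ writes the kernel as $M^2\mu^{-1}e^{i\mu\Psi}b$, with $\Psi$ and $b$ bounded in $C^\infty$. Here $\Psi=\varsigma\,q^*(Z/\varsigma)$, where $q^*$ is the Legendre transform of $q$ in $\zeta$. The Hessian of $q^*$ is $\frac12I+O(\e)$. Thus
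\[
\partial_{X'}\partial_{Y'}\Psi=-\frac{\Gamma'(X)\cdot\tilde\Gamma'(Y)}{2\varsigma}+O(\e)+O(\delta),
\]
which is bounded away from zero. By H\"ormander's $L^2$ theorem for nondegenerate oscillatory integrals \cite[\S2.1]{Sogge}, the corresponding operator has norm
\[
O\bigl(\sigma\cdot M^2\mu^{-1}\cdot\mu^{-1/2}\bigr)=O(\vartheta^{-1/2}).
\]
This completes the proof.
\end{proof}

\medskip
\noindent{\bf 3.4. Resonant interactions: Proof of Proposition~\ref{quadprop}.}

Write $N=N_1$, and put
\[
\Gamma_0=\frac{(N_3N_4)^{1/2}}N,\qquad\Gamma_1=\Bigl(\frac{N_4(N_4+D)}{NN_3}\Bigr)^{1/2}.
\]
By \eqref{hani2}, applied to $u_1u_3$ and to $u_2u_4$,
\begin{equation}\label{crude}
\iint_{J\times\Sigma}|Z|\lesssim\Gamma_0\qquad\text{if } |J|\lesssim\Lambda^{-1}.
\end{equation}
This proves \eqref{quad} when $N_3^2\le C_0N(N_4+D)$, for any fixed $C_0$. We may therefore assume the opposite inequality, with $C_0$ large. Then $N$ is large and
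\[
N_3\ge N^{3/4},\qquad N_4+N^{1/2}\le N_3/C_0,\qquad\Gamma_1\le\Gamma_0 .
\]

After conjugating $Z$ if necessary, we can write $Z=u_au_c\overline{u_bu_d}$, where $u_d=u_4$ and $N_a\ge N_c$. Then $N_a\ge N_2\ge2^{-8}N$ and $N_c\ge N_3$.

By \eqref{crude}, at a cost of $O(\Gamma_0)$ we can replace the indicator function of $[0,T]$ by the sum of $\eta((t-t_Q)/\tau)^4$ over $t_Q\in\tau\Z\cap[0,T]$. These $t_Q$ are covered by $O(1+T\Lambda)$ disjoint intervals $J$ of length $c_1/\Lambda$. Hence it suffices to prove that
\begin{equation}\label{perJ}
\Bigl|\iint\Bigl(\sum_{t_Q\in J}\psi_Q^4\Bigr)\chi^4Z\,dxdt\Bigr|\lesssim\Gamma_1
\end{equation}
for each such $J$. The sum in parentheses depends only on $t$.

By \eqref{tails} and \eqref{comm}, up to errors $O(N^{-A})$, each of $\chi u_a$, $\chi u_b$ and $\chi u_c$ is a sum of $O(1)$ waves. Each of these has a momentum, and has frequencies in the corresponding annulus $N_j/4\le|\xi|\le4N_j$.

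We decompose $\chi u_d$ into Littlewood--Paley pieces with frequencies $|\xi|\le M$, for dyadic $M\ge8N_4$. By \eqref{tails} and \eqref{comm}, the $M$-th piece is $(N_4/M)^2$ times a wave, and the pieces with $M>8N_4+N^{1/2}$ are negligible. Replacing $N_4$ by $M$ multiplies $\Gamma_1$ by at most $M/N_4$.

So it is enough to consider four waves, still called $u_a,u_b,u_c,u_d$. The first three have momenta $\xi_a,\xi_b,\xi_c$, and $u_d$ has frequencies $|\xi|\le M$, where $M\le\e N$. For these we must prove \eqref{perJ} with $M$ in place of $N_4$.

The integral in $x$ vanishes unless $|\xi_b-\xi_c-\xi_a|\le4\e N$. Since $|\xi_a|\ge(2^{-10}-\e)N$, we may assume that
\[
|\xi_a|\ge c_0N,\qquad|\xi_b-\xi_c|\ge c_0N .
\]
Thus Lemmas~\ref{tubelemma} and~\ref{crosslemma} apply to both of the pairs $(u_a,u_d)$ and $(u_b,u_c)$. As $\tau\Lambda\le1$, they give
\[
\sum_{t_Q\in J}\cE_Q(u_a)\cE_Q(u_d)\lesssim\min(1,\ell M),\qquad\sum_{t_Q\in J}\cE_Q(u_b)\cE_Q(u_c)\lesssim1 .
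\]

In each cell we apply \eqref{flatquad} to the four functions $\psi_Qu_j$, with $M+N^{1/2}$ in place of $M$. By \eqref{cell} and the Cauchy--Schwarz inequality, the sum over the cells is bounded by a constant times
\[
\Bigl(\frac{M+N^{1/2}}N\Bigr)^{1/2}\Bigl(\frac{M+D}{N_3}\Bigr)^{1/2}\min(1,\ell M)^{1/2}\approx\Bigl(\frac{M(M+D)}{NN_3}\Bigr)^{1/2}.
\]
This proves \eqref{perJ}, and with it Proposition~\ref{quadprop}. \qed

\end{document}
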